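\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{mydef}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tE}{\tilde E}

\title{The optimal growth gap for almost everywhere regularity\\ of non-diagonal parabolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove almost everywhere H\"older continuity of gradients for parabolic systems whose main part depends on the symmetric gradient, is $p$-elliptic and has $q$-growth. If the growth is governed by one even convex function, the admissible gap is $q/p\le 1+2/(d-1)$, with a doubling condition at the endpoint. If the anisotropy may vary in space and time, the gap is $q/p\le1+2/d$, for solutions obeying the local energy inequality. Both bounds are optimal in every dimension: beyond them there are solutions unbounded on every open set.
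\end{abstract}

\section{Introduction}

Solutions of nonlinear parabolic systems can be singular, so in general one can only expect the gradient to be H\"older continuous on an open set of full measure. For systems with $p$-growth in the full gradient this was proved by Duzaar and Mingione \cite{DM} for $p=2$, by Duzaar, Mingione and Steffen \cite{DMS} for $p\ge2$, and by Scheven \cite{Sche} for $2d/(d+2)<p<2$. Burczak \cite{B} proved it for $p\ge2$ and systems
\begin{equation}\label{sys}
u_{,t}-\divv A(z,u,\D u)=0
\end{equation}
that involve only the symmetric gradient $\D u=(\nabla u+\nabla^Tu)/2$.

In these theorems ellipticity and growth have the same exponent. Here we determine how far apart the two exponents may be. The prototype describes a medium stiffened in one direction:
\begin{equation}\label{prot}
u_{,t}-\divv\Big[(1+|\D u|^2)^{\frac{p-2}2}\D u+(1+|\partial_du_d|^2)^{\frac{q-2}2}\partial_du_d\;e_d\otimes e_d\Big]=0 .
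\end{equation}
For $2d/(d+2)<p\le q$ we show that all its finite-energy weak solutions are almost everywhere regular \emph{if and only if}
\[
\frac qp\le1+\frac2{d-1}.
\]
This bound suffices for a large class of systems \eqref{sys}. When the anisotropy is allowed to move, the threshold drops to $1+2/d$.

We recall the closest earlier work. Parabolic partial regularity is known for degenerate diffusion \cite{BDMi,Ba}, for isotropic Orlicz growth \cite{FILV,OSS1}, for variable exponents \cite{Li}, and for double phase systems with a gap tied to the H\"older exponent of the weight \cite{OSS2}. In all these cases the growth at a given point is described by a single function of the modulus of the gradient. For general convex integrands with $(p,q)$-growth, B\"ogelein, Duzaar and Marcellini \cite{BDMa} constructed variational solutions and proved higher integrability for $2\le p\le q<p+\min\{1,4/d\}$. For minimisers of autonomous convex integrals, partial regularity was obtained by Bildhauer and Fuchs \cite{BF} for $q/p<1+2/d$ and by Sch\"affner \cite{Scha} for $q/p<1+2/(d-1)$. The second bound is also what the local boundedness condition for scalar orthotropic parabolic equations gives for the exponents $(p,\dots,p,q)$, see \cite{DMV}. We know of no earlier partial regularity theorem for general parabolic systems with $(p,q)$-growth.

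Our proof follows the linearisation scheme of \cite{DMS,B}. The new part is the Caccioppoli inequality. To gain one dimension we let the cutoff function vary only on well chosen spheres, as Fonseca and Mal\'y \cite{FM} and Bella and Sch\"affner \cite{BS} do for stationary problems. The parabolic energy norm does not permit this, because a supremum in time cannot be restricted to a typical sphere. We replace the supremum by half a time derivative, which can be so restricted. It is estimated by time shifts or, at the endpoint, by Kaplan's device of testing with the Hilbert transform \cite{K}.

The counterexamples are built from short-lived filaments and from fast travelling bumps. The former are relatives of the stationary examples of Giaquinta \cite{G} and Marcellini \cite{Ma}. The latter resemble examples for equations with divergence-free drift \cite{AD}. We control both by the Fenchel inequality, in the spirit of Brezis and Ekeland \cite{BE}.

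\section{Notation and statement of the results}

Let $d\ge2$, $\Omega\subset\R^d$ and $z=(x,t)\in Q=\Omega\times(-T,0)$. We write $Q_r(z)=B_r(x)\times(t-r^2,t)$, and $(f)_{z,r}$ is the mean of $f$ over $Q_r(z)$. The space of symmetric $d\times d$ matrices is $\Sym$, the convex conjugate of $\Phi$ is $\Phi^*$, and $q'=q/(q-1)$. We abbreviate $L^a(I;X)$ to $L^aX$ and put $F_a(\xi)=((1+|\xi|^2)^{a/2}-1)/a$. Constants $c,C>0$ may change from line to line. Throughout,
\[
\frac{2d}{d+2}<p\le q<\infty,\qquad L\ge1,\qquad 0<\beta<1 .
\]
The map $A:Q\times\R^d\times\Sym\to\Sym$ is measurable in $t$ and $C^1$ in the last variable. We assume the following.
\begin{itemize}
\item $A$ is $p$-elliptic: for $\xi,\zeta\in\Sym$,
\begin{equation}\label{ell}
\partial_\xi A(z,u,\xi)\zeta:\zeta\ge L^{-1}(1+|\xi|)^{p-2}|\zeta|^2 .
\end{equation}
\item $A$ is regular on bounded sets: for each $M$ there are a constant $K_M$ and a modulus of continuity $\mu_M$ such that, whenever $|u|,|\tilde u|,|\xi|,|\tilde\xi|\le M$,
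\begin{gather}
|A(x,t,u,\xi)-A(\tilde x,t,\tilde u,\xi)|\le K_M(|x-\tilde x|+|u-\tilde u|)^\beta,\label{hol}\\
|\partial_\xi A(z,u,\xi)|\le K_M,\qquad|\partial_\xi A(z,u,\xi)-\partial_\xi A(z,u,\tilde\xi)|\le\mu_M(|\xi-\tilde\xi|).\label{c1}
\end{gather}
\item $A$ has $q$-growth:
\begin{equation}\label{gr}
|A(z,u,\xi)|^{q'}\le L\big(1+|A(z,u,\xi):\xi|\big).
\end{equation}
\end{itemize}
We say that $A$ has a \emph{fixed profile} if there is a convex $\Phi:\Sym\to[0,\infty)$ with $\Phi(0)=0$ and
\begin{equation}\label{prof}
\begin{gathered}
L^{-1}|\xi|^p-L\le\Phi(\xi)\le L(1+|\xi|)^q,\\
\Phi(\xi/L)+\Phi^*\big(A(z,u,\xi)/L\big)\le L\big(1+|A(z,u,\xi):\xi|\big).
\end{gathered}
\end{equation}
This is the usual coercivity condition of anisotropic Orlicz theory \cite{CGSW}. It implies \eqref{gr} with another constant. It holds with $\Phi=F$ if $A=\partial_\xi F(\xi)$, where $F$ is convex with $(p,q)$-growth and normalised by $F\ge F(0)=0$. We call $\Phi$ \emph{doubling} if for some $1<a\le b$
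\begin{equation}\label{dbl}
\mu^a\Phi(\xi)\le\Phi(\mu\xi)\le\mu^b\Phi(\xi)\qquad(\mu\ge1).
\end{equation}
The prototype \eqref{prot} has an even doubling profile.

\begin{mydef}
Write $S=A(z,u,\D u)$. A \emph{finite-energy solution} is a distributional solution of \eqref{sys} such that, locally, $u\in L^\infty L^2\cap L^pW^{1,p}$ and $S:\D u\in L^1$. It is \emph{suitable} if $|S||u|\in L^1_{loc}$ and
\begin{equation}\label{lei}
\partial_t\tfrac12|u|^2+S:\D u\le\divv(Su)\qquad\text{in distributions}.
\end{equation}
\end{mydef}

By \eqref{gr}, $S\in L^{q'}_{loc}$. Mollification in $x$ then shows that solutions with $\nabla u\in L^q_{loc}$ are suitable.

\begin{theo}\label{main}
Let $A$ satisfy \eqref{ell}--\eqref{gr} and let $u$ be a finite-energy solution of \eqref{sys}. Assume one of the following.
\begin{itemize}
\item[\rm(F)] $q<p\frac{d+1}{d-1}$, $A$ has a fixed profile $\Phi$, and either $\Phi$ is even or $\nabla u\in L^q_{loc}$.
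\item[\rm(F$'$)] $q=p\frac{d+1}{d-1}$ and $A$ has an even doubling fixed profile.
\item[\rm(V)] $q\le p\frac{d+2}{d}$ and $u$ is suitable.
\end{itemize}
Then there is an open set $\tilde Q\subset Q$ of full measure such that $\nabla u\in C^{\beta,\beta/2}_{loc}(\tilde Q)$ and $u$ is locally $\frac{1+\beta}2$-H\"older continuous in time on $\tilde Q$. The set $\tilde Q$ contains every $z\in Q$ at which, for some $\Lambda<\infty$,
\begin{equation}\label{reg}
\begin{gathered}
\limsup_{r\to0}\big(|(u)_{z,r}|+|(\nabla u)_{z,r}|\big)<\infty,\\
\liminf_{r\to0}\fint_{Q_r(z)}\Big(|\nabla u-(\nabla u)_{z,r}|^p+|S:\D u|\,\one_{\{|\D u|>\Lambda\}}\Big)=0 .
\end{gathered}
\end{equation}
\end{theo}

Neither bound on $q$ can be raised.

\begin{theo}\label{sharp}
Let $d\ge2$, $p>2d/(d+2)$ and $Q=B_1\times(-1,0)$.
\begin{itemize}
\item[\rm(i)] If $q>p\frac{d+1}{d-1}$, then \eqref{prot} has a finite-energy solution that is unbounded on every nonempty open subset of $Q$.
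\item[\rm(ii)] If $q>p\frac{d+2}{d}$, there is a smooth $F(z,\xi)$, even and convex in $\xi$, such that $A=\partial_\xi F$ satisfies \eqref{ell}--\eqref{gr} and \eqref{sys} has a suitable solution unbounded on every nonempty open subset of $Q$. Moreover, for some $\beta>0$,
\begin{equation}\label{ghol}
|A(z,\xi)-A(\tilde z,\xi)|\le C|z-\tilde z|^\beta(1+|\xi|)^{q-1}.
\end{equation}
\end{itemize}
\end{theo}

Below the endpoints our estimates also produce regular solutions, with no evenness assumption.

\begin{cor}\label{exist}
Let $\Omega$ be bounded, $u_0\in L^2(\Omega)$, and let $A$ satisfy \eqref{ell}--\eqref{gr}. Suppose that $q<p\frac{d+2}d$, or that $q<p\frac{d+1}{d-1}$ and $A$ has a fixed profile. Then \eqref{sys} with initial value $u_0$ and zero lateral values has a finite-energy solution with $\nabla u\in C^{\beta,\beta/2}_{loc}$ on an open set of full measure. In the first case this solution is suitable.
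\end{cor}

\begin{rem}
The theorem of \cite{B} is contained in the case $q=p\ge2$, $\Phi=|\xi|^p$. In that case the last term in \eqref{reg} is dominated by the preceding one for large $\Lambda$, so we also recover the description of the regular set given there. The proofs of Theorem \ref{main} and Corollary \ref{exist} apply equally to systems depending on the full gradient, with Poincar\'e's inequality in place of Korn's.
\end{rem}

\section{Outline of the paper}

Section \ref{aux} collects auxiliary inequalities. The argument then has three parts.
\begin{enumerate}
\item Section \ref{loc} proves a Caccioppoli inequality in which the nonstandard growth contributes only a superlinear power of the excess (Lemma \ref{cacc}). Only here is the bound on $q$ needed.
\item Section \ref{part} deduces decay of the excess (Lemma \ref{decay}), iterates it (Lemma \ref{iter}) and proves Theorem \ref{main}.
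\item Section \ref{opt} proves Theorem \ref{sharp}.
\end{enumerate}
Routine proofs and the proof of Corollary \ref{exist} are in the Appendix.

\section{Auxiliary results}\label{aux}

Put $n=d$ in case (V) and $n=d-1$ in cases (F) and (F$'$). Set
\[
q_*=p\frac{n+2}n,\quad\vartheta=\frac n{n+2},\quad m=\min\{p,2\},\quad\bar p=\max\{p,2\},\quad\kappa=\frac{1-\vartheta}2+\frac\vartheta{\bar p}.
\]
Since $p>2d/(d+2)$, we have $1/q_*<\kappa\le1/2$, and $W^{1,m}(B_1)$ embeds compactly into $L^2(B_1)$. Conditions \eqref{gr} and \eqref{prof} persist when $q$ is increased. In Sections \ref{aux}--\ref{part} we therefore assume $q=q_*$ in cases (V) and (F$'$), and $1/\kappa<q<q_*$ in case (F). The alternative $\nabla u\in L^q_{loc}$ in (F) still refers to the original exponent. Thus
\[
\delta:=\kappa-1/q>0 .
\]

\begin{lem}\label{emb}
Let $\frac12\le\varrho\le1$. In case {\rm(V)}, functions on $B_\varrho\times\R$ satisfy
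\[
\|v\|_{L^q}\le C\|v\|_{L^\infty L^2}^{1-\vartheta}\|v\|_{L^pW^{1,p}}^{\vartheta}.
\]
In the other cases, functions on $\partial B_\varrho\times\R$ satisfy
\[
\|v\|_{L^q}\le C\|v\|_{H^s(\R;L^2(\partial B_\varrho))}^{1-\vartheta}\|v\|_{L^p(\R;W^{1,p}(\partial B_\varrho))}^{\vartheta},
\]
with some $s\in(0,\frac12)$ in case {\rm(F)} and with $s=\frac12$ in case {\rm(F$'$)}.
\end{lem}

We need a version of the profile that is quadratic near the origin. Let
\[
\varphi(\sigma)=\int_0^\sigma(1+\tau)^{p-2}\tau\,d\tau,\qquad
\Psi(\xi)=\Big(\Phi(\xi)-\max_{|\zeta|\le1}\Phi(\zeta)\Big)_++\varphi(|\xi|).
\]
Then $\Psi$ is convex, $\Psi(0)=0$, and $\Psi,\Psi^*\ge0$. If $\Phi$ is even, so is $\Psi$.

\begin{lem}\label{hilb}
If $\Phi$ is even and doubling, the Hilbert transform $H$ satisfies $\int_\R\Psi(Hf)\le C\int_\R\Psi(f)$ for $f:\R\to\Sym$.
\end{lem}

\begin{lem}\label{korn}
Let $w_{,t}=\divv G$ in $Q_1$ and $1<a<\infty$. Then
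\[
\|w\|_{L^aW^{1,a}}\le C\big(\|\D w\|_{L^a}+\|w\|_{L^1}+\|G\|_{L^1}\big).
\]
If $\int_{Q_1}w=0$, then also $\|w\|_{L^1}\le C(\|\nabla w\|_{L^1}+\|G\|_{L^1})$.
\end{lem}

\begin{lem}\label{lin}
Let $\mathbb A(t):\Sym\to\Sym$ be linear and measurable in $t$, with $|\mathbb A|\le N$ and $\mathbb A\zeta:\zeta\ge N^{-1}|\zeta|^2$. If $V\in L^2(Q_{3/4})$ solves $V_{,t}=\divv(\mathbb A\D V)$, then
\[
\sup_{Q_{1/2}}\big(|V|+|\nabla V|+|\nabla^2V|+|V_{,t}|\big)\le C(d,N)\|V\|_{L^2(Q_{3/4})}.
\]
\end{lem}

\section{Local estimates}\label{loc}

From \eqref{ell} and \eqref{gr} we get $|A|\le C(1+|\xi|)^{q-1}$ and $A:\xi\ge c|\xi|^p-C$. Fix $M\ge8$. For large $|\xi|$, both $|A|$ and $|\xi|$ are of lower order than $A:\xi$. Hence every sufficiently large $\Lambda>M$ has the following property. If $|\xi|>\Lambda$, $|\xi_0|\le M$, $A=A(z,u,\xi)$ and $A_0=A(z_0,u_0,\xi_0)$, then
\begin{equation}\label{tail}
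A:\xi\ge c\big(1+|\xi|^p+|A|^{q'}\big),\qquad
\big|(A-A_0):(\xi-\xi_0)-A:\xi\big|\le\tfrac12A:\xi .
\end{equation}
Fix such a $\Lambda$. In this section and the next, constants depend only on $M$, $\Lambda$ and the data in the structure conditions.

Let $Q_r(z_0)\Subset Q$ with $r\le1$. Let $\ell=\ell(x)$ be affine, with $|\ell|:=|\ell(x_0)|+|\nabla\ell|\le M$. We transfer
\[
w=\frac{u-\ell}r,\qquad G=S-A(x_0,t,\ell(x_0),\D\ell)
\]
to $Q_1$ by parabolic rescaling of the variables. Then $w_{,t}=\divv G$ and $\D w=\D u-\D\ell$. Split $G=G^a+G^b$, where $G^a=G\one_{\{|\D u|\le\Lambda\}}$.

\begin{mydef}
The excess density and the excess energies are
\begin{gather*}
e=|\D w|^2\one_{\{|\D u|\le\Lambda\}}+S:\D u\,\one_{\{|\D u|>\Lambda\}},\\
E(z_0,r,\ell)=\int_{Q_1}\big(\min\{|w|,|w|^2\}+e\big),\qquad\tE=E+r^{2\beta}.
\end{gather*}
\end{mydef}

If $Q_{r'}(z')\subset Q_r(z_0)$, the definition gives
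\begin{equation}\label{change}
E(z',r',\ell')\le C\Big(\frac r{r'}\Big)^{d+4}\Big(E(z_0,r,\ell)+r^{-2}|(\ell-\ell')(x_0)|^2+|\nabla(\ell-\ell')|^2\Big).
\end{equation}
Freezing the coefficients causes an error of size
\[
\omega=\min\{1,r^\beta(1+|w|)\}\le2r^\beta+\one_{\{|w|>1\}}.
\]

\begin{lem}[Algebraic inequalities]\label{alg}
Almost everywhere in $Q_1$,
\begin{gather}
|G^a|^2\le C(e+\omega^2),\qquad|G^b|+|G^b|^{q'}\le Ce,\label{a1}\\
c\,e-C\omega^2\le G:\D w\le C(e+\omega^2).\label{a2}
\end{gather}
If $A$ has a fixed profile, then also
\begin{equation}\label{a3}
\Psi(\D w/C)+\Psi^*(G/C)\le C(e+\omega^2).
\end{equation}
If $\tE\le K$, then, with constants depending on $K$,
\begin{equation}\label{a4}
\int_{Q_1}(e+\omega^2)\le C\tE,\qquad\|G\|_{L^1}+\|w\|_{L^mW^{1,m}}\le C\tE^{1/2},\qquad\|w\|_{L^pW^{1,p}}\le C\tE^{1/\bar p}.
\end{equation}
\end{lem}

The proof is in the Appendix. The main estimate of the paper is the following.

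\begin{lem}[Caccioppoli inequality]\label{cacc}
Under the assumptions of Theorem \ref{main}, let $\tE=\tE(z_0,r,\ell)\le K$. Then, with constants depending on $K$:
\begin{itemize}
\item[\rm(a)] $\|w\|^2_{L^\infty L^2(Q_{3/4})}\le C\tE$.
\item[\rm(b)] There is $\eta=\eta(x)$ with $\one_{B_{1/2}}\le\eta\le\one_{B_{3/4}}$, $|\nabla\eta|\le8$ and $\|w\|_{L^q(Q_{3/4}\cap\{\nabla\eta\ne0\})}\le C\tE^\kappa$.
\item[\rm(c)] $\displaystyle E(z_0,r/2,\ell)\le C\Big(\int_{Q_{3/4}}|w|^2+r^{2\beta}+\tE^{1+\delta}\Big)$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1. The energy inequality.} Let $\eta\ge0$ be Lipschitz and vanish outside $B_{7/8}$. Let $\chi(t)\ge0$ be smooth and vanish near $t=-1$. We shall use, for almost every $t$,
\begin{equation}\label{en}
\frac12\int\eta^2\chi^2|w|^2(t)\,dx+\int_{-1}^t\!\!\int\eta^2\chi^2G:\D w
\le\int_{-1}^t\!\!\int\Big(\eta^2\chi\chi'|w|^2+2\eta|\nabla\eta|\chi^2|G||w|\Big).
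\end{equation}
In case (V) this follows from \eqref{lei} and the equation, because $\ell$ is independent of $t$ and $S-G$ is independent of $x$.

In cases (F) and (F$'$) we replace $w,G^a,G^b$ by their spatial mollifications $w_\eps,G^a_\eps,G^b_\eps$, with $\eps<1/8$. These satisfy the same linear equation and hence \eqref{en}. By Jensen's inequality, the integral bounds given by \eqref{a1}, \eqref{a3} and \eqref{a4} persist on $B_{7/8}\times(-1,0)$. Moreover,
\begin{equation}\label{prod}
G_\eps:\D w_\eps\to G:\D w\qquad\text{in }L^1(B_{7/8}\times(-1,0)).
\end{equation}
If $\nabla u\in L^q_{loc}$, this follows from H\"older's inequality. If $\Phi$ is even, it follows from Vitali's theorem and the bound
\[
|G_\eps:\D w_\eps|\le C^2\big(\Psi^*(G/C)+\Psi(\D w/C)\big)_\eps .
\]
In particular $\int|G_\eps:\D w_\eps|\le C\tE$ for small $\eps$. We omit the index $\eps$ until it is removed in Steps 5 and 6.

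\emph{Step 2. Choice of the cutoff.} Fix $0\le\chi\le1$ as above, with $\chi=1$ for $t\ge-9/16$. Put $v=\chi w$, extended by zero for $t<-1$ and evenly across $t=0$. Let
\[
Y(\varrho)=\|v\|^2_{L^\infty(\R;L^2(B_\varrho))}+\|v\|^2_{H^s(\R;L^2(B_\varrho))},
\]
where the second term is omitted in case (V). For $\varrho\le7/8$ this quantity is finite: in the mollified cases $v$ has compact support in time and $v_{,t}\in L^{q'}L^2$.

Let $\frac12\le\varrho<\varrho'\le\frac78$ and $h=\varrho'-\varrho$. We claim that there is $\eta$ with $\one_{B_\varrho}\le\eta\le\one_{B_{\varrho'}}$, $|\nabla\eta|\le2/h$ and
\begin{equation}\label{good}
\|v\|_{L^q(\{\nabla\eta\ne0\}\times\R)}\le Ch^{-1}Y(\varrho')^{\frac{1-\vartheta}2}\tE^{\vartheta/\bar p}.
\end{equation}
In case (V) any such cutoff works, by Lemma \ref{emb} and \eqref{a4}. In the other cases let $\mathcal R$ be the set of $\sigma\in(\varrho,\varrho')$ for which
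\[
\|v\|^2_{H^s(\R;L^2(\partial B_\sigma))}\le\frac4hY(\varrho'),\qquad
\|v\|^p_{L^p(\R;W^{1,p}(\partial B_\sigma))}\le\frac4h\|v\|^p_{L^p(\R;W^{1,p}(B_{\varrho'}))}.
\]
By Fubini's theorem and Chebyshev's inequality, $|\mathcal R|\ge h/2$. Take $\eta(x)=|\mathcal R\cap(|x|,1)|/|\mathcal R|$. Its gradient vanishes almost everywhere outside $\{|x|\in\mathcal R\}$. Lemma \ref{emb}, applied on each sphere with radius in $\mathcal R$, gives \eqref{good}.

\emph{Step 3. The supremum.} With this $\eta$, put
\[
R=\tE+h^{-1}\tE^{1/2}Y(\varrho')^{1/2}+h^{-2}\tE^{\frac1{q'}+\frac\vartheta{\bar p}}Y(\varrho')^{\frac{1-\vartheta}2}.
\]
We have $\|G^a\|_{L^2}+\|w\|_{L^mL^2}\le C\tE^{1/2}$ and $\|G^b\|_{L^{q'}}\le C\tE^{1/q'}$. Pair these bounds with the norms of $v$ in $L^2L^2$ and $L^{m'}L^2$ over $B_{\varrho'}$, and with \eqref{good}. This gives
\begin{equation}\label{flux}
\int_{-1}^0\!\!\int\big(|\nabla\eta||G|+\eta^2|w|\big)|\tilde v|\le CR
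\end{equation}
for $\tilde v=v$. The same holds if $\tilde v$ is a time translate of $v$ or its Hilbert transform in time, since both operations are bounded in the three norms used. Now \eqref{en} yields
\begin{equation}\label{sup}
\|\eta v\|^2_{L^\infty L^2}\le CR .
\end{equation}

\emph{Step 4. The fractional time derivative.} For $t<0$ we have
\begin{equation}\label{veq}
v_{,t}=\divv(\chi G)+\chi'w .
\end{equation}
Consider case (F). For $\tau>0$, the identity $|a-b|^2=|a|^2-|b|^2-2(a-b)\cdot b$ gives
\begin{align*}
N(\tau)&:=\int_{-\infty}^0\|\eta(v(t)-v(t-\tau))\|_2^2\,dt\\
&=\int_{-\tau}^0\|\eta v\|_2^2\,dt-2\int_0^\tau\!\!\int_{-\infty}^{-\tau}\!\int\eta^2v_{,t}(t+\sigma)\cdot v(t)\,dx\,dt\,d\sigma .
\end{align*}
Insert \eqref{veq} and integrate by parts. The principal term is $2\eta^2(\chi G)(t+\sigma):\D v(t)$. By Young's inequality it is bounded from above by
\[
2C^2\eta^2\big(\Psi^*(G(t+\sigma)/C)+\Psi(\D w(t)/C)\big).
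\]
Here we use that the same profile serves at the two different times. By \eqref{a3} the integral of this expression in $(x,t)$ is at most $C\tE$. The other terms are covered by \eqref{flux} and \eqref{sup}. Hence $N(\tau)\le C\tau R$, and also $N(\tau)\le CR$ by \eqref{sup}. Since $0<s<1/2$, we get $\int_0^\infty\tau^{-1-2s}N(\tau)\,d\tau\le CR$. This bounds the $H^s$ seminorm of $\eta v$ on the half-line, and so that of its even extension.

In case (F$'$), equation \eqref{veq} holds on the whole line if $\chi G$ and $\chi'w$ are extended oddly. Multiply it by $\eta^2Hv$, where $H$ has symbol $i\operatorname{sgn}\tau$. By Plancherel's theorem, the left-hand side is the squared $H^{1/2}(\R;L^2)$ seminorm of $\eta v$. The principal term $\iint\eta^2\chi G:H\D v$ is bounded in absolute value by $C\tE$. This follows from Young's inequality, the evenness of $\Psi$, Lemma \ref{hilb} and \eqref{a3}. The other terms are covered by \eqref{flux}.

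\emph{Step 5. Absorption.} In all cases we have shown that $Y(\varrho)\le CR$. Since
\[
\frac1{q'}+\frac\vartheta{\bar p}+\frac{1-\vartheta}2=1+\delta
\]
and $\tE\le K$, Young's inequality gives
\[
Y(\varrho)\le\tfrac12Y(\varrho')+C(\varrho'-\varrho)^{-4}\tE .
\]
Iterating over radii between $3/4$ and $7/8$, as in \cite[Lemma 6.1]{Gi}, we obtain $Y(3/4)\le C\tE$. By lower semicontinuity this bound also holds for the unmollified function. This proves (a). Step 2 with $\varrho=\frac12$ and $\varrho'=\frac34$ proves (b), both for $w$ and for each $w_\eps$.

\emph{Step 6. Proof of {\rm(c)}.} Use \eqref{en} with the cutoff from (b) and with a time cutoff $0\le\chi_1\le1$ that vanishes for $t\le-9/16$ and equals $1$ for $t\ge-1/4$. The term containing $G^b$ is at most $C\tE^{1/q'+\kappa}=C\tE^{1+\delta}$. Hence
\[
\iint\eta^2\chi_1^2\,G:\D w\le C\int_{Q_{3/4}}\big(|w|^2+\eta\chi_1|G^a||w|\big)+C\tE^{1+\delta}.
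\]
In the mollified cases $\eta$ depends on $\eps$, but these cutoffs converge uniformly along a subsequence. By \eqref{prod} and the $L^2$ convergence of $w_\eps$ and $G^a_\eps$, the last inequality passes to the limit. Now apply \eqref{a2} on the left and \eqref{a1} on the right, absorb $\iint\eta^2\chi_1^2e$, and use $\omega^2\le C(r^{2\beta}+|w|^2)$. This gives (c).
\end{proof}

\section{Partial regularity}\label{part}

\begin{lem}\label{decay}
There is $C_0$ such that for every $\theta\in(0,1/8)$ one can find $\eps\in(0,1)$ with the following property. If $|\ell|\le M-1$ and $E=E(z_0,r,\ell)\le\eps$, then some affine $\ell'$ satisfies
\[
|\ell'-\ell|\le C_0E^{1/2},\qquad E(z_0,\theta r,\ell')\le C_0\theta^2E+\eps^{-1}r^{2\beta}.
\]
\end{lem}

\begin{proof}
Suppose the claim fails for some $\theta$ and for $\eps=1/k$, $k=2,3,\dots$. Let $z_k,r_k,\ell_k$ be the corresponding data, and let $\eps_k^2\le1/k$ be their excess. The system and the solution may depend on $k$. The claim fails in particular for $\ell'=\ell_k$, so \eqref{change} gives $kr_k^{2\beta}<C(\theta)\eps_k^2$. Thus $\eps_k>0$ and $r_k^\beta/\eps_k\to0$.

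Put $U_k=w_k/\eps_k$. By \eqref{a4}, $U_k$ is bounded in $L^mW^{1,m}$, and $\partial_tU_k$ is the divergence of a sequence bounded in $L^1$. By the Aubin--Lions--Simon theorem \cite{Si}, a subsequence converges in $L^mL^2$. Together with Lemma \ref{cacc}(a) this gives
\[
U_k\to V\quad\text{in }L^2(Q_{3/4}),\qquad\|V\|_{L^2(Q_{3/4})}\le C .
\]

Let $\mathbb A_k(t)=\partial_\xi A(x_k,t_k+r_k^2t,\ell_k(x_k),\D\ell_k)$. On the set $\{|\D u|>\Lambda\}$, the integral of $|G_k|+|\D w_k|$ is at most $C\eps_k^2$. On its complement, \eqref{c1} and the freezing estimate \eqref{freeze} give
\[
|G_k-\mathbb A_k\D w_k|\le C\omega_k+|\D w_k|\,\mu_\Lambda(|\D w_k|).
\]
There $\D w_k$ is bounded and has $L^2$ norm at most $\eps_k$. Also $\int\omega_k\le Cr_k^\beta+\eps_k^2$. Therefore $G_k/\eps_k-\mathbb A_k\D U_k\to0$ in $L^1$.

We may assume that $\mathbb A_k\to\mathbb A$ weakly$^*$ in $L^\infty$, and the ellipticity bounds pass to the limit. Since $\mathbb A_k$ is independent of $x$ and $U_k$ converges strongly, $\mathbb A_k\D U_k\to\mathbb A\D V$ in distributions. So $V$ satisfies the hypotheses of Lemma \ref{lin}. The first-order Taylor polynomial $P$ of $V(\cdot,0)$ at the origin has bounded coefficients, and $|V-P|\le C\theta^2$ on $Q_{2\theta}$.

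Set $\ell_k'(x)=\ell_k(x)+\eps_kr_kP((x-x_k)/r_k)$. Then $|\ell'_k-\ell_k|\le C\eps_k$, and $\tE(z_k,2\theta r_k,\ell_k')\le C(\theta)\eps_k^2$ by \eqref{change}. For large $k$ we apply Lemma \ref{cacc}(c) on $Q_{2\theta r_k}(z_k)$ with $K=1$. We obtain
\[
\limsup_{k\to\infty}\eps_k^{-2}E(z_k,\theta r_k,\ell_k')\le C\theta^{-2}\fint_{Q_{2\theta}}|V-P|^2\le C\theta^2 .
\]
The constants $C$ do not depend on $\theta$. This is a contradiction if $C_0$ exceeds them.
\end{proof}

\begin{lem}\label{iter}
There is $\eps_0>0$ such that, if $|\ell|\le M/4$ and $\tE(z_0,r,\ell)\le\eps_0$, then $\nabla u\in C^{\beta,\beta/2}(Q_{r/2}(z_0))$ and $u$ is $\frac{1+\beta}2$-H\"older continuous in time there. The norms are bounded in terms of $r$, $M$, $\Lambda$ and the data.
\end{lem}

\begin{proof}
Choose $\theta<1/8$ with $C_0\theta^2\le\frac12\theta^{2\beta}$, and take $\eps$ from Lemma \ref{decay}. Fix $z\in Q_{r/2}(z_0)$ as the new centre, and put $r_j=\theta^jr/2$ and $\ell_0=\ell$. At this centre $|\ell_0|\le M/2$, and $E(z,r_0,\ell_0)\le C\eps_0$ by \eqref{change}.

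As long as Lemma \ref{decay} applies, it produces $\ell_j$ such that $E_j=E(z,r_j,\ell_j)$ satisfies
\[
E_{j+1}\le\tfrac12\theta^{2\beta}E_j+\eps^{-1}\eps_0\theta^{2\beta j}.
\]
Hence $E_j\le C\eps_0\theta^{2\beta j}$ and $\sum_j|\ell_{j+1}-\ell_j|\le C\eps_0^{1/2}$. If $\eps_0$ is small, these bounds keep $E_j\le\eps$ and $|\ell_j|\le M-1$, so the induction never stops. By \eqref{a4},
\[
\fint_{Q_{r_j}(z)}\Big(\frac{|u-\ell_j|}{r_j}+|\nabla u-\nabla\ell_j|\Big)\le C\theta^{\beta j}\qquad\text{for all }j\text{ and }z .
\]
Campanato's characterisation of parabolic H\"older spaces finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $z_0$ satisfy \eqref{reg} and put $\ell_r=(u)_{z_0,r}+(\nabla u)_{z_0,r}(x-x_0)$. Choose $M$ with $|\ell_r|\le M/4$ for small $r$, and enlarge $\Lambda$ so that \eqref{tail} holds. Along a sequence $r\to0$ we then have $\int_{Q_1}(|\nabla w|+e)\to0$. Since $w$ has mean zero, Lemma \ref{korn} and \eqref{a1} give
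\[
\|w\|_{L^1}\le o(1)+C\int_{Q_1}\omega\le o(1)+Cr^\beta(1+\|w\|_{L^1}).
\]
Hence $\|w\|_{L^1}\to0$, and $\tE(z_0,r,\ell_r)<\eps_0$ for some $r$. By continuity of the integral, the same holds with the centre $z'=(x_0,t_0+h)$ for small $h>0$. Lemma \ref{iter} gives regularity in $Q_{r/2}(z')$, which is a neighbourhood of $z_0$.

Almost every $z$ is a Lebesgue point of $u$, of $\nabla u$ in the $L^p$ sense, and of $|S:\D u|\one_{\{|\D u|>\Lambda\}}$ for all integers $\Lambda$. At such a point \eqref{reg} holds with any integer $\Lambda>|\D u(z)|$.
\end{proof}

\section{Optimality}\label{opt}

We prove both parts of Theorem \ref{sharp} together, with $n=d-1$ in (i) and $n=d$ in (ii). We work on $\mathbb T\times(-1,0)$, where $\mathbb T=(\R/12\mathbb Z)^d\supset B_1$. A force supported outside $B_1$ will send concentrated pulses of small energy through $B_1$.

The hypothesis $q>p(n+2)/n$ implies $q>2$. It is exactly the condition under which we can fix $\gamma$ with
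\begin{equation}\label{gam}
0<\frac{p(n+2)}2-n<\gamma<\frac{qn}2-n .
\end{equation}
The last inequality is equivalent to $q'(\gamma+n/2)<\gamma+n$.

\begin{lem}[Pulses]\label{pulse}
Let $z_*=(x_*,t_*)\in Q$ and $0<\alpha\le1$. For small $\eps>0$ there are smooth vector fields $v,g$ and a smooth symmetric tensor field $T$ that vanish for $t\notin J:=(t_*-4\eps^\gamma,t_*+4\eps^\gamma)$ and satisfy
\begin{gather*}
v_{,t}=\divv T+g,\qquad T:\D v=0,\qquad g=0\text{ in }Q,\\
\|v\|_{L^\infty L^2}+\|g\|_{L^1L^2}+\|T\|_{L^1L^2}\le C\alpha,\qquad
|\nabla v|\le C\eps^{-1-n/2},\qquad|T|\le C\eps^{-\gamma-n/2}.
\end{gather*}
At each time, the supports of $v$ and $T$ have measure at most $C\eps^n$. For every ball $B$ centred at $x_*$, the norm $\|v(t_*)\|_{L^2(B)}$ stays bounded away from zero as $\eps\to0$. If $n=d-1$, then $\partial_dv_d=0$ and $T$ is a multiple of $e_d\otimes e_d$.
\end{lem}

\begin{proof}
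Let $\tau=(t-t_*)\eps^{-\gamma}$, and let $\chi\in C_c^\infty(-4,4)$ equal $1$ on $[-3,3]$.

For $n=d-1$, write $x=(x',x_d)$. Take $0\ne b\in C_c^\infty(\R^{d-1})$ and a smooth $12$-periodic $\Theta$ with $\Theta(x_d)=x_d$ on $[-1,1]$. Put
\[
v=\alpha\eps^{-n/2}\chi(\tau)\,b\Big(\frac{x'-x_*'}\eps\Big)e_d,\qquad
T=\Theta(x_d)\,\partial_tv_d\;e_d\otimes e_d,\qquad g=(1-\Theta')\,v_{,t}.
\]

For $n=d$, let $j=(-x_2,x_1,0,\dots,0)$ and $\Pi=e_1\otimes e_1+e_2\otimes e_2$. Take $b\in C_c^\infty(\R)$ with $b(0)=1$, and evaluate $b$ and $b'$ at $|x|^2/2$. Define
\[
\bar v=b\,j,\qquad\Sigma=x_2\,(b\,\Pi+b'\,j\otimes j).
\]
We have $\divv(x_2b\,\Pi)=be_2+x_2b'\,\Pi x$ and $\divv(x_2b'j\otimes j)=x_1b'j-x_2b'\,\Pi x$. Hence $\divv\Sigma=\partial_1\bar v$. Since $\D\bar v=\frac12b'(j\otimes x+x\otimes j)$ and $j\cdot x=0$, also $\Sigma:\D\bar v=0$. With $y=(x-x_*-\tau e_1)/\eps$, put
\[
v=\alpha\eps^{-d/2}\chi(\tau)\bar v(y),\quad
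T=-\alpha\eps^{-d/2-\gamma}\chi(\tau)\Sigma(y),\quad
g=\alpha\eps^{-d/2-\gamma}\chi'(\tau)\bar v(y).
\]
The bump lies outside $B_1$ whenever $\chi'(\tau)\ne0$. In both cases the remaining assertions follow by scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
\emph{Step 1. The scheme.} We construct potentials $F^k$ and smooth forces $g^k$ vanishing in $Q$. Let $u^k\in C([-1,0];L^2(\mathbb T))$ solve
\[
u^k_{,t}-\divv S^k=g^k,\qquad S^k=\partial_\xi F^k(z,\D u^k),\qquad u^k(-1)=0 .
\]
In case (i), $F^k(\xi)=F_p(\xi)+F_q(\xi_{dd})$ for all $k$. In case (ii), $F^0=F_p$, and each $F^k-F_p$ will be smooth, nonnegative, and even and convex in $\xi$, with bounded $\xi$-gradient. The theory of monotone operators \cite[Ch.~2, \S1]{L} gives a unique solution in $L^pW^{1,p}$, with $\partial_du_d^k\in L^q$ in case (i). It may be used as a test function.

Start with $g^0=0$. Let $\mathcal Q_1,\mathcal Q_2,\dots$ be cylinders forming a base of the topology of $Q$. At stage $k$, take a pulse $(v,T,g)$ with $z_*\in\mathcal Q_k$, amplitude $\alpha=\alpha_k\le2^{-k}$ and width $\eps=\eps_k$. Put $g^k=g^{k-1}+g$. Testing with $u^k$ gives
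\begin{equation}\label{unif}
\|u^k\|_{L^\infty L^2}^2+\iint S^k:\D u^k\le C\|g^k\|^2_{L^1L^2}\le C .
\end{equation}

In case (ii) we also change the potential. Fix $\nu$ with $q'(\gamma+d/2)<\nu<\gamma+d$, and let $\lambda=\eps^{-\nu}$. Let $h$ be smooth, even and convex, with $h=0$ on $[-1,1]$ and $h(\sigma)=|\sigma|-2$ for $|\sigma|\ge3$. Put
\[
F^k(z,\xi)=F^{k-1}(z,\xi)+\lambda\,h\big(T(z):\xi/\lambda\big).
\]

\emph{Step 2. The solution follows the pulse.} Fix $\alpha$ and let $\eps\to0$. We claim that
\begin{equation}\label{follow}
\|u^k-u^{k-1}-v\|_{L^\infty L^2}\to0,\qquad\D u^k\to\D u^{k-1}\text{ in measure}.
\end{equation}
Before the interval $J$ the two solutions coincide. To treat $J$, take $\phi\in C^\infty(\mathbb T;\R^d)$ and put $y=u^k-\phi-v$. We use $S^k:\D u^k=F^k(\D u^k)+(F^k)^*(S^k)$, the Fenchel inequality and $T:\D v=0$. They give
\begin{align*}
\frac d{dt}\frac12\|y\|_2^2&=-\int(S^k-T):(\D u^k-\D\phi-\D v)+\int g^{k-1}\cdot y\\
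&\le\int\Big(F^k(\D\phi+\D v)+(F^k)^*(T)+|T||\D\phi|\Big)+\|g^{k-1}\|_2\|y\|_2 .
\end{align*}
Since $\partial_dv_d=0$ in case (i) and $T:\D v=0$ in case (ii),
\[
F^k(\D\phi+\D v)\le C(\phi,F^{k-1})\,(1+|\D v|^p+|T|).
\]
Next, $(F^k)^*(T)=0$ where $T=0$. Elsewhere it is at most $C(1+|T|^{q'})$ in case (i). In case (ii) it is at most $2\lambda$, because $h(\sigma)\ge\sigma-2$. The supports of $v$ and $T$ have space-time measure $O(\eps^{\gamma+n})$. So the first integral on the right, integrated over $J$, is bounded by a constant times
\[
\eps^\gamma+\eps^{\gamma+n-p(1+n/2)}+\eps^{n/2}+\eps^{\gamma+n-q'(\gamma+n/2)},
\]
plus $C\eps^{\gamma+d-\nu}$ in case (ii). All these exponents are positive, by \eqref{gam} and the choice of $\nu$. Therefore
\[
\limsup_{\eps\to0}\ \sup_J\|y\|_2\le\|u^{k-1}(t_*)-\phi\|_2 .
\]
As $\phi$ is arbitrary and $u^{k-1}$ is continuous in $L^2$, the first limit in \eqref{follow} holds on $J$.

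After $J$ we have $v=0$, and both functions solve the same equation. By monotonicity $\|u^k-u^{k-1}\|_2$ does not increase. By \eqref{ell}, its square at the end of $J$ also controls the subsequent integral of $(1+|\D u^k|+|\D u^{k-1}|)^{p-2}|\D u^k-\D u^{k-1}|^2$. Since $|J|\to0$, this proves \eqref{follow}.

The support of $v(t_*)$ has measure tending to zero, while its $L^2$ norm near $x_*$ does not tend to zero. By \eqref{follow} and continuity in time, $\|u^k\|_{L^\infty(\mathcal Q_k)}\to\infty$ as $\eps\to0$.

\emph{Step 3. Choice of the parameters.} Given $\alpha_k$, choose $\eps_k\le2^{-k}$ so small that
\[
\|u^k-u^{k-1}\|_{L^\infty L^2}\le C\alpha_k,\quad
\big|\{|\D u^k-\D u^{k-1}|>2^{-k}\}\big|\le2^{-k},\quad
\|u^k\|_{L^\infty(\mathcal Q_k)}>k .
\]
The last property defines an open subset of $L^2(Q)$. We choose the later amplitudes so small that it survives in the limit. Then $u^k\to u$ in $C([-1,0];L^2)$, and $u$ is unbounded on every nonempty open subset of $Q$. By \eqref{unif} and Korn's inequality, $u^k$ is bounded in $L^pW^{1,p}$. Moreover, $\D u^k\to\D u$ almost everywhere.

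\emph{Step 4. The limit system in case {\rm(ii)}.} The stress added at stage $k$ is $A_k=T_k\,h'(T_k:\xi/\lambda_k)$. It is monotone in $\xi$. For a fixed $\sigma>0$ we have $|T_k|^{q'}\le C\eps_k^\sigma\lambda_k$. Where $A_k\ne0$, we have $|T_k:\xi|\ge\lambda_k$ and $A_k:\xi\ge\lambda_k|h'|$. As $|h'|\le1$, it follows that
\[
|A_k|^{q'}\le C\eps_k^\sigma\,A_k:\xi,\qquad A_k=0\quad\text{for }|\xi|\le c\lambda_k^{1/q}.
\]
So the sum defining $F=\lim F^k$ is locally finite in $\xi$. Hence $F$ is smooth and $A=\partial_\xi F$ satisfies \eqref{ell}--\eqref{c1}. By H\"older's inequality,
\[
\sum_k|A_k|\le C\Big(\sum_k\eps_k^{\sigma(q-1)}\Big)^{1/q}\Big(\sum_kA_k:\xi\Big)^{1/q'}.
\]
This gives \eqref{gr} for $A$, and uniformly for all $\partial_\xi F^k$. Finally, $|A_k|\le C\eps_k^{\sigma(q-1)}|\xi|^{q-1}$ and $|\partial_zA_k|\le C\eps_k^{-N}(1+|\xi|)$ for a fixed $N$. Interpolating between these two bounds and summing gives \eqref{ghol} for small $\beta>0$.

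\emph{Step 5. The limit solution.} In both cases $S^k\to S=A(z,\D u)$ almost everywhere, and $S^k$ is bounded in $L^{q'}$ by \eqref{gr} and \eqref{unif}. So $u$ solves \eqref{sys} in $Q$. It has finite energy by Fatou's lemma. This proves (i).

In case (ii), each $u^k$ satisfies \eqref{lei} in $Q$ with equality. The sequence $u^k$ is bounded in $L^{p(d+2)/d}$, so it converges in $L^p$. The part $\partial_\xi F_p(\D u^k)$ of $S^k$ converges weakly in $L^{p'}$. The rest of $S^k$ is dominated by $\sum_j|T_j|\in L^1L^2$, so it converges in $L^1L^2$. Thus $|S||u|\in L^1$ and $S^ku^k\to Su$ in distributions. Fatou's lemma gives \eqref{lei} for $u$.
\end{proof}

\section{Conclusions}

For finite-energy solutions, almost everywhere regularity has the threshold $q/p=1+2/(d-1)$ when the profile is fixed and even. For suitable solutions of general systems the threshold is $q/p=1+2/d$. The examples explain the difference. A fixed anisotropy can conduct energy along a filament, which is concentrated in $d-1$ directions. A moving anisotropy can carry a bump, which is concentrated in all $d$ directions.

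Several questions are not settled here. We do not know whether \eqref{dbl} is needed at the endpoint (F$'$). For a profile that is not even, the larger range is proved only for solutions with $\nabla u\in L^q_{loc}$ and for those of Corollary \ref{exist}. We make no claim of optimality within the smaller class $\nabla u\in L^q_{loc}$. We also have no bound on the Hausdorff dimension of the singular set.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{emb}]
On an $n$-dimensional ball or sphere, the Gagliardo--Nirenberg inequality reads
\[
\|f\|_{q_*}\le C\|f\|_2^{1-\vartheta}\|f\|_{W^{1,p}}^\vartheta .
\]
Since $\vartheta q_*=p$, integration in time gives the first assertion.

For the second, let $v=\sum_{k\ge0}v_k$ be an inhomogeneous Littlewood--Paley decomposition in time. Put $a_k=2^{ks}\|v_k\|_{L^2L^2}$ and $b_k=\|v_k\|_{L^pW^{1,p}}$. Plancherel's theorem gives $\|(a_k)\|_{\ell^2}\le C\|v\|_{H^sL^2}$. The Littlewood--Paley inequality, applied at each point of the sphere to $v$ and its gradient, gives $\|(b_k)\|_{\ell^{\bar p}}\le C\|v\|_{L^pW^{1,p}}$. Define $\rho$ and $s$ by
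\[
\frac1\rho=\frac{1-\vartheta}2+\frac\vartheta p,\qquad
s(1-\vartheta)=\frac1\rho-\frac1q=\frac{1-\vartheta}2+\frac1{q_*}-\frac1q .
\]
Then $1>1/\rho\ge\kappa>1/q$. Thus $0<s\le\frac12$, with equality exactly when $q=q_*$. By H\"older's inequality in time,
\[
2^{ks(1-\vartheta)}\|v_k\|_{L^\rho L^{q_*}}\le Ca_k^{1-\vartheta}b_k^\vartheta .
\]
The right-hand side lies in $\ell^{1/\kappa}\subset\ell^q$. It remains to use, with $X=L^{q_*}\subset L^q$, the embedding
\[
B^{1/\rho-1/q}_{\rho,q}(\R;X)\subset L^q(\R;X),\qquad1\le\rho<q<\infty .
\]
This holds for every Banach space $X$. Indeed, Bernstein's inequality gives $B^{1/\rho-1/q_i}_{\rho,1}\subset L^{q_i}$ for $\rho<q_0<q<q_1$, and one applies real interpolation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hilb}]
By \eqref{dbl}, $\Psi(\mu\xi)\ge\mu^{a_0}\Psi(\xi)$ for $\mu\ge1$, where $a_0=\min\{a,p,2\}>1$. Treating $|\xi|\le\frac12$ and $|\xi|>\frac12$ separately gives $\Psi(2\xi)\le C\Psi(\xi)$. Hence $\Psi(\mu\xi)\le C\mu^{b_0}\Psi(\xi)$ for some $b_0$ and all $\mu\ge1$.

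Let $\|\cdot\|_\lambda$ be the norm on $\Sym$ with unit ball $\{\Psi\le\lambda\}$. Then $\|\xi\|_\lambda^{a_0}\le\Psi(\xi)/\lambda$ if $\Psi(\xi)>\lambda$, and $\|\xi\|_\lambda^{b_0}\le C\Psi(\xi)/\lambda$ otherwise. Fix $1<a_1<a_0$ and $b_1>b_0$. By John's theorem, each $\|\cdot\|_\lambda$ is equivalent to a Euclidean norm, with a constant depending only on $d$. So $H$ is bounded on $L^{a_1}$ and $L^{b_1}$ with values in $(\Sym,\|\cdot\|_\lambda)$, uniformly in $\lambda$. Splitting $f$ at the level $\Psi(f)=\lambda$ gives
\[
|\{\Psi(Hf)>\lambda\}|\le C\int_{\{\Psi(f)>\lambda\}}\Big(\frac{\Psi(f)}\lambda\Big)^{a_1/a_0}+C\int_{\{\Psi(f)\le\lambda\}}\Big(\frac{\Psi(f)}\lambda\Big)^{b_1/b_0}.
\]
Integrate over $\lambda>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{korn}]
Let $\psi\in C_c^\infty(B_1)$ be radial with integral one. The moments $\int\psi w\,dx$ and $\int w\otimes\nabla\psi\,dx$ do not both vanish on any nonzero rigid motion. By Korn's inequality, these moments and $\|\D w(t)\|_a$ control $\|w(t)\|_{W^{1,a}}$. By the equation, the moments oscillate in time by at most $C\|G\|_{L^1}$. Their time averages are at most $C\|w\|_{L^1}$. This gives the first inequality. The second follows from Poincar\'e's inequality in space and the same oscillation bound.
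\end{proof}

\begin{proof}[Proof of Lemma \ref{lin}]
Spatial mollifications of $V$, and their spatial derivatives, solve the same system. Test with $\zeta^2V$ for a cutoff $\zeta$, and use $\|\nabla(\zeta V)\|_2\le\sqrt2\|\D(\zeta V)\|_2$. This bounds the $L^\infty L^2\cap L^2W^{1,2}$ norm on a smaller cylinder by the $L^2$ norm. Repeating the argument bounds every spatial derivative in $L^\infty L^2$, and hence in $L^\infty$. The equation then bounds $V_{,t}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{alg}]
For $|\xi|\le\Lambda$ we have
\begin{equation}\label{freeze}
|A(x,t,u,\xi)-A(x_0,t,\ell(x_0),\xi)|\le C\omega .
\end{equation}
If $r|w|\le1$, then $|u|\le2M+1$ and this follows from \eqref{hol}. Otherwise $\omega=1$, and it follows from $|A|\le C(1+\Lambda)^{q-1}$.

On $\{|\D u|\le\Lambda\}$, \eqref{freeze} and \eqref{c1} give $|G|\le C(|\D w|+\omega)$. On the same set, \eqref{ell} and \eqref{freeze} with $\xi=\D\ell$ give $G:\D w\ge c|\D w|^2-C\omega|\D w|$. On $\{|\D u|>\Lambda\}$ we use \eqref{tail}. This proves \eqref{a1} and \eqref{a2}.

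For \eqref{a3}, note that $\Psi=\varphi(|\cdot|)$ on the unit ball and that $\Psi^*\le\min\{\varphi^*(|\cdot|),\Phi^*+C\}$. On $\{|\D u|\le\Lambda\}$ both $\D w$ and $G$ are bounded, and $\varphi,\varphi^*$ are at most quadratic on bounded sets. On the complement, convexity, \eqref{prof} and \eqref{tail} give
\[
\Phi\Big(\frac{\D w}{2L}\Big)+\Phi^*\Big(\frac G{2L}\Big)+\varphi(|\D w|)+1\le C(1+S:\D u)\le Ce .
\]

Finally, $|\{|w|>1\}|\le E$, so $\int\omega^2\le C\tE$. If $\tE\le K$, the definition of $E$, \eqref{tail} and \eqref{a1} give
\[
\|w\|_{L^1}+\|G\|_{L^1}+\|\D w\|_{L^m}\le C\tE^{1/2},\qquad\|\D w\|_{L^p}\le C\tE^{1/\bar p}.
\]
Lemma \ref{korn} yields \eqref{a4}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exist}]
Increase $q$ so that $2<q<q_*$. Fix an exponent $q_1>q$ allowed by the conventions of Section \ref{aux}; we apply Sections \ref{loc} and \ref{part} with $q_1$. The maps $A^k=A+k^{-1}\partial_\xi F_q$ satisfy the structure conditions uniformly in $k$, with the profile $\Phi+k^{-1}F_q$ in the second case. They have standard $q$-growth, so the Cauchy--Dirichlet problem has a solution $u^k\in L^qW^{1,q}_0$ by \cite{L}. This solution falls under (V) or (F).

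By the energy estimate and compactness, along a subsequence $u^k\to u$ in $L^a$ for all $a<p(d+2)/d$ and weakly in $L^pW_0^{1,p}$. Also $S^k\rightharpoonup\hat S$ in $L^{q'}$, and $1+|S^k:\D u^k|$ converges weakly$^*$ to a finite measure $\mu$. The limit satisfies $u_{,t}=\divv\hat S$ and takes the initial value $u_0$ weakly.

Almost every $z_0$ is a Lebesgue point of $u$, $\nabla u$ and $\hat S$ at which $\mu$ has finite upper parabolic density. Fix such a point, and put
\[
z_r=(x_0,t_0+r^2/32),\qquad\ell_r=(u)_{z_r,r}+\nabla u(z_0)(x-x_0).
\]
Rescale $u^k$ on $Q_r(z_r)$, and let first $k\to\infty$ and then $r\to0$. Lemma \ref{korn}, applied to $u$ and $\hat S-\hat S(z_0)$, gives $\|w^k\|_{L^1}\to0$. The density bound keeps the excess and $\|G^k\|_{L^{q'}}$ bounded. By Lemma \ref{cacc}(a),(b) and \eqref{a4}, $w^k$ is bounded in $L^{p(d+2)/d}(Q_{3/4})$ and in $L^{q_1}(Q_{3/4}\cap\{\nabla\eta\ne0\})$. By interpolation it tends to zero in $L^2$ on the first set and in $L^q$ on the second. Now \eqref{en} and \eqref{a2} show that the excess of $u^k$ on $Q_{r/2}(z_r)$ tends to zero.

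For a fixed small $r$ and all large $k$, Lemma \ref{iter} therefore bounds $\nabla u^k$ in $C^{\beta,\beta/2}$ on $Q_{r/4}(z_r)$, which is a neighbourhood of $z_0$. So $\nabla u^k\to\nabla u$ locally uniformly on an open set of full measure, and $\nabla u$ is H\"older continuous there. Hence $\hat S=A(z,u,\D u)$. Since $S^k:\D u^k\ge-C$, Fatou's lemma shows that $u$ has finite energy. If $q<p(d+2)/d$, then $u^k\to u$ in $L^q$, and \eqref{lei} passes to the limit as well.
\end{proof}

\end{document}
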